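\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\hh}{\mathfrak h}
\newcommand{\qq}{\mathfrak q}
\newcommand{\dd}{\mathfrak d}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\sfs}{\mathsf s}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfe}{\mathsf e}
\newcommand{\step}[2]{\medskip\noindent{\bf step #1} #2.\\}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

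\title{Rigidity and instability of the blow up dynamics for equivariant solutions to the energy critical Schr\"odinger map problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study arbitrary finite time blow up solutions of $\pa_tu=u\wedge\Delta u$, from $\R^2$ to the sphere, which are equivariant of degree one and have energy close to that of the harmonic map $Q$. If $\nabla u_0\in H^{1+\alpha}$ for some $\alpha>0$, the solution concentrates one copy of $Q$ at a scale $\la(t)$, and
$$\mbox{either}\quad \la(t)=\kappa\frac{T-t}{|\log(T-t)|^2}(1+o(1))\quad\mbox{or}\quad\la(t)\le (T-t)^{1+c}$$
for some $\kappa,c>0$. The law found by Merle, Rapha\"el and Rodnianski for prepared data is thus universal, apart from a regime which is faster by a power. We also prove that every smooth solution obeying this law is unstable.

\medskip\noindent{\bf R\'esum\'e.} Nous \'etablissons la rigidit\'e et l'instabilit\'e de la loi d'explosion de Merle, Rapha\"el et Rodnianski pour les applications de Schr\"odinger \'equivariantes de degr\'e un.
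\end{abstract}

\section*{Version fran\c{c}aise abr\'eg\'ee}
Soit $u$ une solution \'equivariante de degr\'e un, d'\'energie proche de celle de $Q$, telle que $\nabla u_0\in H^{1+\alpha}$, et qui explose au temps $T$. Le Th\'eor\`eme \ref{th1} affirme que son \'echelle de concentration est soit \'equivalente \`a $\kappa(T-t)|\log(T-t)|^{-2}$, soit major\'ee par $(T-t)^{1+c}$. D'apr\`es le Th\'eor\`eme \ref{th2}, toute solution lisse du premier type est limite de solutions qui restent lisses au-del\`a de $T$.

\section{Setting of the problem and main results}

Our subject is the Schr\"odinger map equation
\begin{equation}\label{sm}
\pa_tu=u\wedge\Delta u,\qquad u_{|t=0}=u_0,\qquad u(t,x)\in\mathbb S^2,\quad x\in\R^2 .
\end{equation}
The energy $E(u)=\int|\nabla u|^2dx$ is conserved and scale invariant. Let $e_3=(0,0,1)$ and $R=e_3\wedge\cdot$. We work in the class $\Sigma$ of finite energy maps $u=e^{\theta R}v(r)$ with $v(0)=e_3$ and $v(\infty)=-e_3$. On $\Sigma$ one has $E\ge8\pi$, with equality at the rotations and dilations of
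$$Q=e^{\theta R}(\sfs(r),0,\sfc(r)),\qquad \sfs(r)=\frac{2r}{1+r^2},\qquad \sfc(r)=\frac{1-r^2}{1+r^2}.$$

We use the following Cauchy theory, due to Gustafson, Kang and Tsai \cite{GKT}. If $u_0\in\Sigma\cap\dot H^2$ and $E(u_0)-8\pi$ is small, there is a unique maximal solution $u\in C([0,T),\Sigma\cap\dot H^2)$. It depends continuously on $u_0$ in $\dot H^1$ and stays close to the orbit of $Q$. If $T<\infty$, the scale of the closest harmonic map is $O(\sqrt{T-t})$. For Theorem \ref{th2} we also use the classical theory of smooth solutions \cite{SSB,McG}: the condition $\nabla u\in H^\infty$ propagates on $[0,T)$, and the flow is continuous in this topology on compact subintervals. (The higher energy estimates only require $\nabla u\in L^2_tL^\infty_x$, which the Brezis--Gallou\"et inequality reduces to the $\dot H^2$ bound.)

In equivariance classes $k\ge2$ there is no finite time blow up near the harmonic map \cite{GKT,GNT,BPT}. For $k=1$, $Q$ is unstable in $\dot H^1$ \cite{BT}, and Merle, Rapha\"el and Rodnianski \cite{Note,MRR} constructed smooth solutions which concentrate $Q$ at the scale $\kappa(T-t)|\log(T-t)|^{-2}$. Perelman \cite{P} then obtained the scales $(T-t)^{1/2+\nu}$, $\nu>1$, in $\dot H^1\cap\dot H^3$. Recently Jendrej, Xu, Yuan and Zhao \cite{JXYZ} obtained the scales $(T-t)^L|\log(T-t)|^{-2L/(2L-1)}$, $L=1,2,\dots$, from smooth data.

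All of these are constructions from prepared data. To our knowledge, the only known bound for an arbitrary blow up solution near $Q$ was $\la\les\sqrt{T-t}$. The instability of the first regime, predicted in \cite{Note,MRR} from the modulation equations, had not been proved.

\begin{theorem}[Rigidity of the blow up law]\label{th1}
There is a universal $\delta>0$ with the following property. Let $u_0\in\Sigma$ satisfy $E(u_0)<8\pi+2\pi\delta^2$ and $\nabla u_0\in H^{1+\alpha}$ for some $\alpha\in(0,1)$. Assume that $T<\infty$. Then there are continuous parameters $\la(t)>0$, $\Theta(t)\in\R$ and $u^*\in\dot H^1$ such that
\begin{equation}\label{res}
u(t,x)-e^{\Theta(t)R}Q\Big(\frac{x}{\la(t)}\Big)\to u^*\quad\mbox{in }\dot H^1\mbox{ as }t\to T .
\end{equation}
Moreover, with $\gamma=\min(\alpha/4,10^{-3})$, exactly one of the following holds.
\begin{itemize}
\item[(i)] $\Theta(t)$ has a finite limit, and for some $\kappa>0$,
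$$\la(t)=\kappa\frac{T-t}{|\log(T-t)|^2}\Big(1+O\Big(\frac{\log|\log(T-t)|}{|\log(T-t)|}\Big)\Big).$$
\item[(ii)] $\la(t)\le(T-t)^{1+\gamma/4}$ for all $t$ close to $T$.
\end{itemize}
\end{theorem}

\begin{theorem}[Instability]\label{th2}
Assume in addition that $\nabla u_0\in H^\infty$ and that (i) holds. Then there are $\eps_0>0$ and data $u_0^\eta\in\Sigma$, indexed by a disc of $\mathbb C$ centered at $0$, with $u_0^0=u_0$ and $\eta\mapsto\nabla u_0^\eta$ continuous into $H^\infty$, such that the set of $\eta$ whose solution has lifespan at most $T+\eps_0$ lies on a Lipschitz curve. In particular $u_0$ is a limit, in every Sobolev norm, of data whose solutions are smooth on $[0,T+\eps_0]$.
\end{theorem}

Both cases of Theorem \ref{th1} occur. The solutions of \cite{MRR} satisfy (i), while those of \cite{P} (after time reversal) and of \cite{JXYZ} with $L\ge2$ satisfy (ii). Hence the law of \cite{Note,MRR} is the slowest possible concentration at this regularity, and all the solutions constructed there are unstable. The closest rigidity theorems that we know concern the self-dual Chern--Simons--Schr\"odinger equation \cite{Kim} and the Calogero--Moser derivative NLS \cite{JKKK}. These equations have a conserved quantity above the scaling, which is not available here.

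The classification is not complete. We do not show that for $C^\infty$ data case (ii) reduces to the rates of \cite{JXYZ} and to flat ones, and our $\gamma$ is not optimal. Nor do we describe the rotation by $\pi$ which is expected for the perturbed solutions of Theorem \ref{th2}.

\section{Strategy of the proof}

\noindent{\bf step 1} Choice of gauge.\\
The Hasimoto transform of \cite{CSU,GKT,BT} gives a field $q$ which is small in $L^2$. Using the classical factorization of the linearized operator, we turn it into a solution $p$ of the \emph{free} Schr\"odinger equation with a cubic source and a source localized at the scale $\la(t)$.

\step{2}{Control of the radiation}
We prove a local decay estimate which only requires $|\la\la_t|\ll1$. No monotonicity of $\la$ and no lower bound on it are needed. High frequencies are treated by freezing $\la$, and low frequencies by the positivity of the kernel $(|t-t'|+\la(t)^2+\la(t')^2)^{-1}$. Uniform dispersive bounds with a moving scale were obtained for $k=2$, by another method, in \cite{BPT}.

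\step{3}{Derivation of the law}
Iterating this estimate on the intervals $(T-h,T)$, we show that the wave reaching the bubble is essentially a constant $\Gamma(h)$. With $\sigma=\log(1/h)$ and $|\xi|\approx\la/h$, we obtain
$$\xi\log(h/\la^2)\approx\Gamma,\qquad \Gamma_\sigma\approx-\xi ,$$
from which the dichotomy follows. This is an averaged form of the nonlocal law known for the harmonic map heat flow \cite{BHK,DPW}, and of the charge equation for a planar point interaction \cite{CCF}.

\step{4}{Instability}
For two solutions of type (i) with the same blow up time, the complex parameter of the bubble is a Lipschitz function of $q$. Freeing the blow up time leaves one real parameter out of two.

\medskip\noindent{\bf Notation.} We write $\|\cdot\|_p$ for the norm of $L^p(r\,dr)$, and fix a smooth nonincreasing $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
$$\|f\|_X=\|\jb y^{-1}f\|_4,\qquad\|g\|_{X'}=\|\jb yg\|_{4/3},\qquad\beta(g)=\int_0^\infty g\,y\,dy .$$
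Then $\jb y^{1/4}\in X$ and $\|\jb y^{1/4}g\|_1\les\|g\|_{X'}$. The Hardy operators
$$\cA f=f+\int_r^\infty f\frac{d\rho}\rho,\qquad \hh[f]=\int_0^\infty|f(\rho)|\min\Big(1,\frac{\rho^2}{r^2}\Big)\frac{d\rho}{\rho}$$
are bounded on $L^p$ for $1<p<\infty$, and $\cA$ is also bounded on $L^1$. Moreover $\hh[f]$ decreases, $r^2\hh[f]$ increases, and $r\hh[f]\les\|f\|_2$.

For radial functions,
\begin{equation}\label{ker}
-ie^{i\tau\Delta}f(r)=-\frac12\int_0^\infty K(\tau,r,\rho)f(\rho)\rho\,d\rho,\qquad K=\frac1\tau e^{i\frac{r^2+\rho^2}{4\tau}}J_0\Big(\frac{r\rho}{2\tau}\Big).
\end{equation}
We use the radial estimates $\|e^{it\Delta}f\|_{L^2_tL^\infty_x}\les\|f\|_2$ \cite{St,Tao} and $\|r^{1/2}e^{it\Delta}f\|_{L^4_tL^\infty_x}\les\|f\|_2$ \cite{KTV}. Together with the usual Strichartz estimates, duality and \cite{CK}, they show that a radial solution of $ip_t+\Delta p=G+F$ satisfies
\begin{equation}\label{str}
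\|p\|_{L^\infty L^2}+\|p\|_{L^4L^4}+\|r^{1/2}p\|_{L^4L^\infty}\les\|p(t_0)\|_2+\|G\|_{L^2L^1}+\|F\|_{L^{4/3}L^{4/3}} .
\end{equation}
If $G=0$, the norm $\|p\|_{L^2L^\infty}$ may be added on the left. Also, the $L^\infty L^2$ norm of the wave generated by $F$ is $\les\|r^{-1/2}F\|_{L^{4/3}L^1}$.

\section{Choice of gauge}

\noindent{\bf step 1} The reduced field.\\
Let $e$ be the unit tangent field along $v$ which is parallel in $r$ and equals $(1,0,0)$ at $r=\infty$. The frame $(e,v\wedge e)$ identifies tangent vectors with complex numbers. Let $\nu$ be the coordinate of $e_3-v_3v$, and $q$ that of $v_r+(e_3-v_3v)/r$. Then $v_t$ has coordinate $i\psi$, where $\psi=q_r+(1+v_3)q/r$, and $q,q_r,q/r\in C_tL^2$. In our conventions, the identities of \cite[Section 3]{BT} read $E=8\pi+2\pi\|q\|_2^2$, so that $\|q\|_2<\delta$, and
\begin{gather}
\nu_r=-v_3\Big(q-\frac\nu r\Big),\qquad\pa_rv_3=\Re\bar\nu\Big(q-\frac\nu r\Big),\qquad\pa_tv_3=-\frac1r\pa_r(r\Im\bar\nu q),\label{ode}\\
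iq_t+\Delta q=Wq,\qquad W=\frac{2(1+v_3)}{r^2}-\frac{|q|^2}2+B,\qquad B=\int_r^\infty\Big(|q|^2-\frac{2\Re\bar\nu q}\rho\Big)\frac{d\rho}\rho .\label{qeq}
\end{gather}
Also $\nu_t+iS\nu=-iv_3\psi$, where $S=e_t\cdot(v\wedge e)=-\frac12|q|^2+\frac1r\Re\bar\nu q+B$.

Put $\omega=\nu/(1-v_3)\in\mathbb C\cup\{\infty\}$ and $Z=r\omega$. Then $\nu=\frac{2\omega}{1+|\omega|^2}$, $v_3=\frac{|\omega|^2-1}{|\omega|^2+1}$, and
\begin{equation}\label{ric}
Z_r=\frac r2(q+\omega^2\bar q),\qquad\Big(\frac1Z\Big)_r=-\frac{\bar q+\omega^{-2}q}{2r},\qquad Z_t+iSZ=\frac{ir}2(\psi-\omega^2\bar\psi).
\end{equation}
We write $\hh=\hh[q]$ and $\qq=|q|+\hh$.

\step{2}{The scale}
Fix a nonzero $\varphi\ge0$ in $C^\infty_c(\frac12,2)$ with $\int\sfc\varphi\,dy=0$.

\begin{lemma}\label{scale}
There is a unique $\la(t)>0$ with $\int v_3(t,\la y)\varphi(y)dy=0$, and it is $C^1$. With $\zeta(t)=Z(t,\la(t))$,
\begin{gather}
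\Big|\omega-\frac\zeta r\Big|\les r\hh\ \ (r\ge\la/4),\qquad\Big|\frac1\omega-\frac r\zeta\Big|\les r\hh\ \ (r\le4\la),\qquad\big||\zeta|-\la\big|\les\la\int_{\la/2}^{2\la}|q|dr,\label{close}\\
|\la_t|\les\int_{1/2}^2|q(\la y)|dy,\qquad|(\la^2)_t|\les\delta,\qquad\la^2\les\delta(T-t).\label{lat}
\end{gather}
\end{lemma}

\begin{proof}
Take $r_0$ with $|\omega(r_0)|=1$ and integrate \eqref{ric} from $r_0$. A continuity argument gives $|Z-Z(r_0)|\les r^2\hh\les\delta r$ for $r\ge r_0/8$, and $|1/Z-1/Z(r_0)|\les\hh$ for $r\le8r_0$. Hence $v_3=\sfc(r/r_0)+O(\delta)$. The zeros of $\mu\mapsto\int v_3(\mu y)\varphi\,dy$ therefore lie at $r_0(1+O(\delta))$. There, by \eqref{ode}, the derivative in $\log\mu$ is $-\int\sfs^2\varphi+O(\delta)<0$. This defines $\la$.

Integrating from $\la$ instead of $r_0$ gives \eqref{close}; the last bound uses the vanishing mean of $v_3$. Differentiating this mean with \eqref{ode} gives the first two bounds in \eqref{lat}. The third follows because $\la$ is comparable to the scale of \cite{GKT}, and so tends to $0$.
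\end{proof}

Let $y=r/\la$. By \eqref{close} and the monotonicity properties of $\hh$, we have $|\nu|\les\sfs(y)+r\hh$ and $|v_3-\sfc(y)|\les\sfs(y)r\hh+r^2\hh^2$. Since $\sfs(y)/r=2\la^{-1}\jb y^{-2}$ decreases, we can split
\begin{equation}\label{split}
W=\la^{-2}\tilde V(y)+W_0+W_1,\qquad\tilde V=\frac4{y^2(1+y^2)},\qquad|W_0|\les\frac{\hh}{\la\jb y^2},\qquad|W_1|\les\cA(\qq^2).
\end{equation}

\step{3}{Removal of the singular potential}
Let $V=8(1+y^2)^{-2}$ and define
$$\cT f=-2\int_y^\infty\frac{f(\rho)}{1+\rho^2}\frac{d\rho}\rho,\qquad\cV f=-Vf-\int_y^\infty V'f\,d\rho,\qquad\Pi f=\frac14\int_0^\infty Vf\,y\,dy .$$
Then $\Pi1=1$, $\cV1=0$, and $\cV$ is bounded from $X_2=\jb y^2L^2\supset X$ to $X'$. Put
$$\bq(t,y)=q(t,\la y),\qquad\bp=(1+\cT)\bq,\qquad p(t,r)=\bp(t,r/\la).$$
Direct integration gives $\Pi\bp=0$ and
$$\bq=\bp-\frac{1+y^2}{4y^2}\int_0^yV\bp\,\rho\,d\rho=\bp+\frac{1+y^2}{4y^2}\int_y^\infty V\bp\,\rho\,d\rho .$$
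By Hardy's inequalities, $\bp$ and $\bq$ have comparable norms in $L^2$, $L^4$, $X$ and $y^{-1/2}L^\infty$. Moreover
\begin{equation}\label{pq}
\|\bq-\bp\|_2\les\|\jb y^{-2}\bp\|_2,\qquad\|\cT f\|_1\le\|\jb y^{-2}f\|_1 .
\end{equation}

With $A=-\pa_y+\sfc/y$ one has $\mathcal H=A^*A=-\Delta+y^{-2}-V$ and $AA^*=-\Delta+\tilde V$. Since $\pa_y(1+\cT)=A^*$ and $\mathcal H\pa_y=\pa_y(-\Delta+\cV)$, we get
$$(1+\cT)(-\Delta+\tilde V)=(-\Delta+\cV)(1+\cT).$$
This holds on $C_c^\infty(0,\infty)$, and by density, in distributions on $\R^2$, on $\{f:f,f_y,f/y\in L^2\}$. Thus \eqref{qeq} becomes
\begin{equation}\label{peq}
ip_t+\Delta p=G+F,\qquad G=\la^{-2}g(t,r/\la),\qquad g=\cV\bp+g_1 .
\end{equation}
Here $F$ is the image of $W_1q$ under the rescaled operator $1+\cT$, and
$$g_1=(1+\cT)(\la^2W_0\bq)-4i\la\la_t\int_y^\infty\frac{\rho\,\bq\,d\rho}{(1+\rho^2)^2}.$$
H\"older's and Hardy's inequalities, with \eqref{lat} and \eqref{split}, give
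\begin{gather}
\|g_1\|_{X'}\les\|\hh\|_2\|\bq\|_X+|\la_t|\,\|q\|_2\les\delta\|\bp\|_X,\qquad\|G\|_1\les\|g\|_{X'}\les\|\bp\|_X,\label{g1}\\
\|F\|_{4/3}\les\|q\|_4^3,\qquad\|F\|_1\les\delta\|q\|_4^2,\qquad\|r^{1/2}F\|_1\les\|r^{1/2}q\|_\infty .\label{F}
\end{gather}

Finally we check that $p(0)\in H^{1+\alpha}(\R^2)$. We have $p_r=\psi-(v_3-\sfc(y))q/r$. Hence the components of $\nabla p(0)$ are sums of products of components of $\Delta u_0$ or $\nabla u_0$ with bounded functions whose gradient is $O(1+1/r)$. Such functions are multipliers of $H^\alpha(\R^2)$, by the Gagliardo form of the norm and the inequality $\|r^{-\alpha}f\|_2\les\|f\|_{H^\alpha}$.

\section{Control of the radiation}

In this section $\|\cdot\|$ is the $L^2_t$ norm with values in $\mathbb C$, $X$ or $X'$, and $o(1)$ refers to $\delta\to0$. For $t'<t$ we write $\tau=t-t'$, $\la=\la(t)$ and $\mu=\la(t')$. By \eqref{lat}, $\tau+\la^2\sim\tau+\mu^2$. In rescaled variables the Duhamel kernel is
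$$\cE(t,t')g(y)=-i\big[e^{i\tau\Delta}\mu^{-2}g(\cdot/\mu)\big](\la y).$$
Let $\mathsf k(s)=s^{-1/2}(1+s)^{-5/8}$ and $\mathsf k_a(\tau)=a^{-2}\mathsf k(\tau/a^2)$. We call a kernel \emph{short range} if its norm is $\les\mathsf k_\la(\tau)+\mathsf k_\mu(\tau)$. Then
\begin{equation}\label{short}
g\mapsto\cE(t,t')g+\frac{\beta(g)}{2(\tau+\la^2)}\quad\mbox{is short range from $X'$ to $X$}.
\end{equation}
For $\tau\le\la^2$ this is the $L^{4/3}\to L^4$ dispersive estimate. For $\tau\ge\la^2$ it follows from $|\tau K-1|\les((r^2+\rho^2)/\tau)^{1/8}$. In \eqref{short} one may replace $\la^2$ by $\mu^2$ or by $\la^2+\mu^2$.

Short range kernels are bounded on $L^2_t$. Indeed the $\mathsf k_\la$ part is dominated by the maximal function, and the $\mathsf k_\mu$ part is the adjoint of such an operator.

Let $ds=dt/\la^2$. By \eqref{lat}, $s$ ranges over a half line and $|\pa_s\log\la|\les\delta$. The map $f\mapsto\tilde f=\la f$ is an isometry from $L^2(dt)$ to $L^2(ds)$. Suppose $M\delta\ll1$. If $s-s'\ge M$ then $\tau\gtrsim M(\la^2+\mu^2)$, so this part of a short range operator has norm $\les M^{-1/8}$. If $s-s'\le M$, then $\la/\mu$ and $\tau/(\mu^2(s-s'))$ are $1+O(M\delta)$. Dominated convergence therefore gives the following.

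\smallskip\noindent\emph{Freezing principle.} A short range kernel $\mu^{-2}N(\tau/\mu^2,\la/\mu)$, with $N$ norm continuous on $(0,\infty)^2$, acts on $\tilde f$ as the convolution with $N(s,1)$, up to an operator of norm $o(1)$.

\begin{proposition}\label{lin}
For each $\eps>0$ there is $C_\eps$ such that the following holds if $\delta$ is small enough. Let $w\in L^2((t_0,T),X)$ satisfy $\Pi w=0$ and
$$w(t)=c(t)+f(t)+\int_{t_0}^t\cE(t,t')g(t')dt',\qquad g=\cV w+g_1,$$
with $c(t)\in\mathbb C$. Then $\|w\|\le\eps\|c\,1_{g\ne0}\|+C_\eps(\|f\|+\|g_1\|)$.
\end{proposition}

\begin{proof}
Write $\beta(t)=\beta(g(t))$, and extend all functions by zero for $t<t_0$.

\step{1}{High frequencies}
The kernel $(1-\Pi)\cE$ is short range. By \eqref{ker}, the weighted kernel $\jb r^{-1}K\jb\rho^{-1}$ belongs to $L^4(r\,dr\,\rho\,d\rho)$ and depends continuously on $\tau$ and on dilations. So $\cE$ is compact and norm continuous from $X'$ to $X$. Applying $1-\Pi$ and freezing, we obtain
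\begin{equation}\label{conv}
\tilde w-\mathcal K*\cV\tilde w=\mathsf r,\qquad\mathcal K(s)=-i1_{s>0}(1-\Pi)e^{is\Delta},\qquad\|\mathsf r\|\les\|f\|+\|g_1\|+o(1)\|w\|.
\end{equation}
The symbol $\mathcal M(z)=1-\int e^{izs}\mathcal K(s)\cV\,ds$ is a compact perturbation of the identity on the Hilbert space $X_2$. It is norm continuous in $z\in\R$ and tends to $1$ at infinity. For $z\neq0$ it equals $1-(1-\Pi)(\Delta+z+i0)^{-1}\cV$.

Suppose $\mathcal M(z)\phi=0$. Then $\Pi\phi=0$ and $(\Delta+z+V)\nabla\phi=0$ on $\R^2$; for $z=0$ this follows by continuity of the symbol. So $\phi'$ is a solution of $\mathcal H\phi'=z\phi'$ which is regular at the origin.
\begin{itemize}
\item If $z<0$, then $\phi'\in L^2$, and it vanishes because $\mathcal H\ge0$.
\item If $z>0$, then $\phi'=ay^{-1/2}e^{i\sqrt zy}+o(y^{-1/2})$. A nonzero regular solution is a multiple of a real one, and behaves like $a'y^{-1/2}\cos(\sqrt zy+\theta)$ with $a'\ne0$. So again $\phi'=0$.
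\item If $z=0$, then $\phi'$ is a multiple of $\sfs$, and $\phi$ is a multiple of $p_0=\log(1+y^2)-1$.
\end{itemize}
We have $\Pi p_0=0$ and $\cV p_0=4(1+y^2)^{-2}$, so $\beta(\cV p_0)=2\ne0$.

By the Fredholm alternative and compactness, $\|\phi\|_{X_2}\le C(z_0)\|\mathcal M(z)\phi\|_{X_2}$ for $|z|\ge z_0>0$. In the same way, $\|\phi\|_{X_2}\les\|\mathcal M(z)\phi\|_{X_2}+|\beta(\cV\phi)|$ for $|z|\le1$. We apply Plancherel's theorem, and use \eqref{conv} once more to pass from $X_2$ to $X$. For $z_0\le1$ this gives
\begin{equation}\label{high}
\|w\|\le C\|\tilde\beta_{\le z_0}\|+C(z_0)\big(\|f\|+\|g_1\|+o(1)\|w\|\big),
\end{equation}
where $\tilde\beta_{\le z_0}$ is the part of $\tilde\beta$ with frequencies $|z|\le z_0$, and $C$ is universal.

\step{2}{Low frequencies}
For $N\ge1$ the symmetric kernel
$$\mathsf N_N(t,t')=\frac1{|t-t'|+N(\la^2+\mu^2)}=\int_0^\infty e^{-x|t-t'|}e^{-xN\la^2}e^{-xN\mu^2}dx$$
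is positive definite. Applying $\Pi$ to the equation and using \eqref{short},
$$\frac12\int_{t_0}^t\mathsf N_1(t,t')\beta(t')dt'=c(t)+O_{L^2}(\|f\|+\|g\|).$$
Multiply by $\bar\beta$, integrate up to $T'<T$ and take real parts. The left side becomes $\frac14\iint\mathsf N_1\beta\bar\beta$, which is at least $\frac14\iint(\mathsf N_1-\mathsf N_N)\beta\bar\beta$.

For fixed $N$, the kernel $\mathsf N_1-\mathsf N_N$ is short range, so we may let $T'\to T$. It freezes to the convolution with $(|s|+2)^{-1}-(|s|+2N)^{-1}$. The Fourier transform of this function is
$$\int_0^\infty(e^{-2x}-e^{-2Nx})\frac{2x\,dx}{x^2+z^2}.$$
It is nonnegative and continuous, and equals $2\log N$ at $z=0$. So for some $z_0=z_0(N)$,
$$\log N\,\|\tilde\beta_{\le z_0}\|^2\le C\|g\|\big(\|c\,1_{g\ne0}\|+\|f\|+\|g\|\big)+o(1)\|g\|^2 ,$$
with $C$ universal. Insert this in \eqref{high} and use $\|g\|\les\|w\|+\|g_1\|$. Choosing $N$ large and then $\delta$ small concludes the proof.
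\end{proof}

Let $I_h=(T-h,T)$. We shall use a localized version. If the equation of Proposition \ref{lin} holds on $I_{2h}$ with $t_0=T-4h$, then
\begin{equation}\label{loc}
\|w\|_{L^2(I_h)}\le\eps\big(\|c\|_{L^2(I_{2h})}+\|w\|_{L^2(I_{4h})}\big)+C_\eps\big(\|f\|_{L^2(I_{2h})}+\|g_1\|_{L^2(I_{4h})}\big).
\end{equation}
To see this, multiply the equation by $\chi((T-t)/h)$. The commutator with $\cE$ gains a factor $\tau/h$. Its scalar part is $\les h^{-1}\|g\|_{L^1(I_{4h})}$ and is put in $c$. Its short range part is $\les h^{-1}(\delta h/\tau)^{1/8}$, since $\la^2\les\delta h$. It thus has norm $\les\delta^{1/8}$ and is put in $f$.

\begin{proposition}\label{glob}
On $[0,T)$ one has $\|\bp\|_{L^2X}+\|q\|_{L^4L^4}+\|r^{1/2}q\|_{L^4L^\infty}\les\delta$.
\end{proposition}

\begin{proof}
On an interval of length $s_0$ in the variable $s$, H\"older's inequality gives $\|\bp\|\le s_0^{1/4}\|p\|_{L^4L^4}$. For a small universal $s_0$, \eqref{str}, \eqref{g1}, \eqref{F} and a continuity argument give $\|\bp\|\les\delta$ on such an interval.

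Fix $T'<T$. We apply Proposition \ref{lin} to $w=\bp1_{t<T'}$, with $g$ truncated in the same way. For $t<T'$ take $c=0$, and let $f$ be the wave generated by $p(0)$ and $F$. By \eqref{str}, its norm is $\les\delta+\|q\|^3_{L^4((0,T')\times\R^2)}$.

For $t>T'$ the equation holds with $c=-\Pi\int\cE g$ and $f=-(1-\Pi)\int\cE g$. This $c$ is supported where $g=0$. Separating the last $M$ units of $s$ before $T'$, this part of $f$ has norm $\les M^{-1/8}\|w\|+\sqrt M\delta$. With $M$ large and then $\delta$ small, we get $\|w\|\les\delta+\|q\|_{L^4((0,T')\times\R^2)}^3$. We conclude by \eqref{str} and continuity in $T'$.
\end{proof}

\section{The incoming wave}

From now on $\eps$ is a small universal constant, and $\delta$ is chosen after it. A subscript $0$, as in $C_0$, $\les_0$ or $O_0$, allows dependence on $\alpha$ and on an upper bound for $\|p(0)\|_{H^{1+\alpha}}+T+T^{-1}$. Sums over $H$ run over $H=h,2h,4h,\dots$. Extending functions by zero for $t<0$, set
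$$m(h)=h^{-1/2}\|\bp\|_{L^2(I_h,X)},\qquad n(h)=h^{-1/4}\|q\|_{L^4(I_h\times\R^2)},\qquad\bar m(h)=\sum_H(h/H)^{1/8}m(H).$$
By Proposition \ref{glob}, $h^{1/2}m+h^{1/4}n\les\delta$.

For $h\le T/4$ and $t\in I_{2h}$, write Duhamel's formula as $p=P+\Phi+p^{\rm new}$. Here $P$ is generated by $p(0)$ and by $F$ before $T-4h$. The term $\Phi$ is generated by $G$ before $T-4h$, and $p^{\rm new}$ by $G+F$ on $I_{4h}$. By \eqref{str}, \eqref{g1}, \eqref{F} and the dispersive estimates on each $I_{2H}\setminus I_H$,
\begin{align*}
&\|p^{\rm new}\|_{L^\infty L^2\cap L^4L^4}\les h^{1/2}m(4h)+h^{3/4}n(4h)^3,\\
&\|\Phi\|_\infty\les\sum m(H),\qquad\|\Phi\|_4\les\sum H^{1/4}m(H),\\
&\|P\|_\infty\les C_0+\delta\sum n(H)^2,\qquad\|P\|_4\les C_0+\sum H^{1/2}n(H)^3 .
\end{align*}
The bound on $\|\Phi\|_4$ comes from interpolating each piece between $L^2$ and $L^\infty$. The part of $p^{\rm new}$ due to $F$ is also $\les h^{3/4}n(4h)^3$ in $L^2L^\infty$.

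For $\tau,\tau'\sim H$ we have
\begin{equation}\label{Khol}
|K(\tau,r,\rho)-K(\tau',0,\rho)|\les\frac1H\Big(\frac{|\tau-\tau'|+r^2}H\Big)^{1/8}\jb{\rho/\sqrt H}^{1/4}.
\end{equation}
Since $\la^2\les H$ on $I_{2H}$, it follows that
\begin{equation}\label{Phi}
|\Phi(t,r)-\Phi(t,0)|\les(r^2/h)^{1/8}\bar m(h),\qquad|\Phi(t,0)-\Phi(T,0)|\les\bar m(h).
\end{equation}

\begin{lemma}\label{rough}
We have $m(h)\les_0h^{-1/32}$ and $n(h)\les_01$. For $t\in I_h$,
$$\la\les_0h^{31/32},\qquad\|q\|_{L^2(r<2\sqrt h)}+\|q-p\|_2\les_0h^{15/32}.$$
\end{lemma}

\begin{proof}
Apply \eqref{loc} to $\bp$ with $c=\Phi(t,0)$. By \eqref{Phi}, $\|\Phi(t,\la\cdot)-c\|_X\les\delta^{1/8}\bar m$. With the bounds above, this gives
$$m(h)\le C\eps\sum m(H)+C_0+C_\eps\delta\sum n(H)^2,\qquad n(h)\les C_0+\sum\big(H^{1/4}m(H)+H^{1/2}n(H)^3\big).$$
Let $m_1=\sup h^{17/64}m$ and $n_1=\sup h^{1/64}n$, the suprema being taken over $h\ge h'>0$. Using $H^{1/4}n(H)\les\delta$, we get
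$$m_1\le C\eps m_1+C_0+C_\eps\delta^2n_1,\qquad n_1\les C_0+m_1+\delta^2n_1 .$$
So $n_1\les_01$ uniformly in $h'$. The first inequality, now with the weight $h^{1/32}$, gives the bound on $m$. The second then gives $n\les_01$.

By \eqref{lat}, $\la\les hm(h)$ on $I_h$. Finally \eqref{pq} gives
\begin{equation}\label{pq2}
\|q-p\|_2\les\la\|P+\Phi\|_\infty+\|p^{\rm new}\|_2,
\end{equation}
and the last assertion follows.
\end{proof}

The next lemma shows that the cubic term does not send waves back to focus at $(T,0)$. The key point is that outgoing waves are regular in the variable $r^2$.

\begin{lemma}\label{hol}
There is $P_*\in\mathbb C$, with $|P_*|\les_01$, such that $|P(t,r)-P_*|\les_0h^\gamma\jb{r/\sqrt h}^{1/4}$ for $t\in I_{2h}$.
\end{lemma}

\begin{proof}
Let $D_zf(r)=f(\sqrt{r^2+z})-f(r)$. For $z\le1$, the Cauchy--Schwarz inequality and Fubini's theorem give $\|D_zf\|_2\les\sqrt z\|\jb r^{-1}f_r\|_2$.

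\step{1}{Regularity in $r^2$}
We claim that for small $H$,
\begin{equation}\label{Dz}
\|D_zq(t)\|_2\les_0H^{1/16}\qquad(t\in I_{2H},\ 0<z\le8\pi H).
\end{equation}
By Lemma \ref{rough} we may replace $q$ by $p$. The free evolution is bounded in $H^1$. The sources acting on $I_{H^{1/4}}$ contribute $O_0(H^{15/128})$ in $L^2$. The part of $F$ in $r>H^{-1/8}$ contributes $O_0(H^{1/16})$, by the last remark after \eqref{str}.

Let $F_1$ be what remains of $G+F$. On its support $\tau\gtrsim H^{1/4}$. Since $\|rG\|_{4/3}\le\la^{1/2}\|g\|_{X'}$, we also have $\|\jb rF_1\|_{L^{4/3}L^{4/3}+L^2L^1}+\|rF_1\|_{L^{4/3}L^{4/3}}\les_0H^{-1/8}$. The identity $2i\tau\nabla e^{i\tau\Delta}=e^{i\tau\Delta}x-xe^{i\tau\Delta}$ and the Strichartz estimates give
$$\Big\|\jb r^{-1}\nabla\int e^{i\tau\Delta}F_1dt'\Big\|_2\les_0H^{-3/8}.$$
This proves \eqref{Dz}.

\step{2}{Contribution of one dyadic interval}
We claim that for $T-H/2\le t\le T$,
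\begin{equation}\label{dyad}
\int_{I_{2H}\setminus I_H}|e^{i(t-t')\Delta}F(t')(r)|\,dt'\les_0H^{1/64}\jb{r/\sqrt H}^{1/4}.
\end{equation}
By \eqref{F} we may assume that $H$ is small. Let $r_1=H^{1/32}$ and $F_2=Wq1_{r>r_1}$. By \eqref{split} and \eqref{pq},
$$\|F-F_2\|_1\les(r_1^{1/2}+\la^{1/2})\|q\|_4^3+(\la/r_1)^{1/4}\|\bp\|_X .$$
The mean of this over $I_{2H}$ is $O_0(H^{1/64})$, so it suffices to consider $F_2$.

Write $W=U-\frac12|q|^2$. By \eqref{ode} and \eqref{qeq}, $|U|\les r^{-2}$ and $\int_{r_1}^\infty|U_r|dr\les r_1^{-2}$. So, on $r>r_1$, we have $\|U\|_2\les r_1^{-1}$ and $\|D_zU\|_2\les\sqrt z\,r_1^{-2}$.

Take $z=4\pi\tau$, which is half a period of $e^{i\rho^2/4\tau}$ in the variable $\rho^2$. With $\phi(\rho)=J_0(r\rho/2\tau)F_2(\rho)$,
$$2\Big|\int e^{i\rho^2/4\tau}\phi\,\rho\,d\rho\Big|\le\|D_z\phi\|_{L^1(\rho>r_1)}+\|\phi\|_{L^1(r_1^2<\rho^2<r_1^2+z)} .$$
On $\rho>r_1$ we have $|D_zJ_0(r\rho/2\tau)|\les\min(1,r/r_1)$. By \eqref{Dz} and H\"older's inequality, the right side is therefore
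$$\les_0\big(H^{1/16}+(r/r_1)^{1/4}+H^{1/4}\|q\|_4\big)\big(r_1^{-1}+\|q\|_4^2\big)+H^{1/2}r_1^{-2}.$$
Averaging in $t'$ and using $n\les_01$ proves \eqref{dyad}.

\step{3}{Summation}
By \eqref{dyad}, $P(T,0)$ converges as $h\to0$ to some $P_*$, with an error $O_0(h^{1/64})$. Since $2\gamma<\alpha$, the free evolution varies by $O_0((h+r^2)^\gamma)$ between $(t,r)$ and $(T,0)$.

By \eqref{F} and Proposition \ref{glob}, $\jb r^{1/4}F\in L^1L^1$. Hence, by \eqref{Khol} and \eqref{dyad}, the interval $I_{2H}\setminus I_H$ contributes to $P(t,r)-P(T,0)$ at most
$$C_0\min(H^{1/64},h^{1/8}H^{-5/4})\jb{r/\sqrt h}^{1/4}.$$
The sum over $H$ is $\les_0h^{1/648}\jb{r/\sqrt h}^{1/4}$.
\end{proof}

Let $\beta(t)=\beta(g(t))$ and $\mathcal B(h)=\int_{I_h}\beta\,dt=O(hm(h))$. By \eqref{ker}, $\Phi(T,0)$ differs from $-\frac12\int_0^{T-4h}\frac{\beta\,dt'}{T-t'}$ by an integral to which $I_{2H}\setminus I_H$ contributes
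$$O\Big(\sup_{I_{2H}}(\la^2/H)^{1/8}\,m(2H)\Big)=O_0(H^{11/128}).$$
This integral is therefore a constant plus $O_0(h^\gamma)$. Integrating by parts, we find a constant $\Gamma_0=O_0(1)$ such that
$$P_*+\Phi(T,0)=\Gamma(h)+O(\sfe),\qquad\Gamma(h):=\Gamma_0-\int_h^T\frac{\mathcal B(h')}{2h'^2}dh',\qquad\sfe:=\bar m(h)+C_0h^\gamma .$$
With \eqref{Phi}, \eqref{pq2} and Lemma \ref{hol}, this gives
\begin{equation}\label{const}
\|q(t)-\Gamma(h)\|_{L^2(r<2\sqrt h)}\les\sqrt h\,\sfe\qquad(t\in I_h).
\end{equation}
Moreover, on $I_{2h}$, the function $\bp$ satisfies the equation required in \eqref{loc}, with
\begin{equation}\label{cf}
c=P_*+\Phi(t,0)=\Gamma(h)+O(\sfe),\qquad h^{-1/2}\|f\|_{L^2(I_{2h})}\les\delta^{1/8}\bar m+C_0h^\gamma .
\end{equation}
In particular,
\begin{equation}\label{mG}
m(h)\le C\eps(|\Gamma(h)|+\bar m(h))+C_0h^\gamma .
\end{equation}

\section{Derivation of the law and proof of Theorem \ref{th1}}

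Let $\sigma=\log(1/h)$, $\xi=i\zeta(T-h)/h$ and $L=\log(h/\la(T-h)^2)$.

\begin{lemma}[Modulation equations]\label{mod}
We have $\xi L=\Gamma+O(\sfe)$ and $\Gamma_\sigma=-\xi+O_0(h^\gamma)$.
\end{lemma}

\begin{proof}
Let $\ell=\sqrt h$ and $t\in I_h$. For $r\ge\la/4$, the last equation in \eqref{ric} reads
\begin{equation}\label{Zt}
Z_t=\frac{ir}2\pa_r(q-\omega^2\bar q)+\mathcal R,\qquad\mathcal R=ir\omega\omega_r\bar q+\frac i2(1+v_3)(q-\omega^2\bar q)-iSZ .
\end{equation}
By \eqref{close}, $|\mathcal R|\les r^2\Omega\,\cA(\Omega|q|)$, where $\Omega=\la r^{-2}+\qq$.

We need a trilinear estimate. If $\Omega_j=a_j\mu r^{-2}+f_j$ with $a_j,f_j\ge0$, then
\begin{equation}\label{tri}
\int_\mu^{2\ell}\Omega_1\cA(\Omega_2|f|)\,r\,dr\les\big(a_1a_2+a_1\|f_2\|_2+a_2\|f_1\|_2\big)\|f(\mu\cdot)\|_X+\ell^{1/2}\|f_1\|_4\|f_2\|_4\|f\|_4 .
\end{equation}
This follows from the Fubini, Hardy and H\"older inequalities, together with $\|y^{-2}\log(ey)f\|_{L^2(y>1)}\les\|f\|_X$.

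For $\la\le r\le2\ell$, \eqref{ric} and Lemma \ref{rough} give $|\omega|\les_0\la/r+h^{15/32}$. Hence
\begin{equation}\label{Zexp}
Z=\zeta+\frac12\int_0^rq\,\rho\,d\rho+O_0(\la h^{15/32}+rh^{45/32}).
\end{equation}

\step{1}{The first equation}
Let $\Psi=\chi(r/\ell)-\chi(r/\la)$, so that $\int\Psi\,dr/r=\log(\ell/\la)$. From \eqref{Zt},
\begin{equation}\label{flux}
\frac d{dt}\int Z\Psi\frac{dr}r=-\frac i2\int(q-\omega^2\bar q)\Psi_r\,dr+\int(\mathcal R\Psi+Z\Psi_t)\frac{dr}r .
\end{equation}
By \eqref{const}, the region $r\sim\ell$ contributes $\frac i2\Gamma+O(\sfe)$ to the first term on the right. By \eqref{lat} and \eqref{tri}, everything else is $O(\|\bp\|_X+\ell^{1/2}\|q\|_4^3)$. On the other hand, \eqref{Zexp} and \eqref{const} give
$$\int Z\Psi\frac{dr}r=\zeta\log\frac\ell\la+\frac\Gamma4\int\chi(r/\ell)\,r\,dr+O(h\sfe).$$
The middle term does not depend on $t$, and $\zeta\log(\ell/\la)\to0$ as $t\to T$. Integrating over $I_h$ gives $-\frac12\zeta(T-h)L=\frac i2h\Gamma+O(h\sfe)$, which is the first equation.

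\step{2}{The second equation}
Let $\chi_\ell=\chi(r/\ell)$ and
$$\mathcal Z(t)=-\int Z\,\pa_r\chi_\ell\,dr-\frac12\int p\chi_\ell\,r\,dr .$$
By \eqref{pq} and Lemma \ref{rough}, $\|q-p\|_1\les_0\la h^{15/32}+\la^2/\ell\les_0h^{5/4}$. So \eqref{Zexp} gives $\mathcal Z=\zeta+O_0(h^{5/4})$. By \eqref{Zt} and \eqref{peq},
$$\mathcal Z_t=\frac i2\int(G+F)\chi_\ell\,r\,dr+\frac i2\int(q-p-\omega^2\bar q)\Delta\chi_\ell\,r\,dr+O\Big(\int_\ell^{2\ell}|\mathcal R|\frac{dr}r\Big).$$
We use \eqref{tri} with $\mu=\ell$ and $a_j=\la/\ell$, and obtain
$$\Big|\mathcal Z_t-\frac i2\beta\Big|\les_0(\la/\ell)^{1/4}\|\bp\|_X+\ell^{1/2}\|q\|_4^3+h^{1/4}+\la\ell^{-3/2}\|q\|_4 .$$
The mean of the right side over $I_h$ is $O_0(h^\gamma)$. Thus $\mathcal B(h)=2i\zeta(T-h)+O_0(h^{1+\gamma})$. Since $\Gamma_\sigma=-\mathcal B/2h$, the second equation follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]\leavevmode

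\step{1}{The dichotomy}
Let $f^\sharp(\sigma)=\sup_{\sigma'\le\sigma}e^{-\gamma(\sigma-\sigma')}|f(\sigma')|$, with $\sigma'\ge\log(4/T)$. Then $\bar m\les m^\sharp+C_0h^\gamma$ with a universal constant. So \eqref{mG} gives $\sfe\le C\eps\Gamma^\sharp+C_0h^\gamma$.

For $\sigma\ge\sigma_0$ large, Lemma \ref{rough} gives $L\ge\sigma/2$. By Lemma \ref{mod}, $|\Gamma_\sigma|\le C\Gamma^\sharp/\sigma+C_0h^\gamma$. Integrate this from $\sigma'$ to $\sigma$, using $\Gamma^\sharp(\sigma'')\le e^{\gamma(\sigma-\sigma'')}\Gamma^\sharp(\sigma)$. We get
$$\Gamma^\sharp\le|\Gamma|+\frac{C}{\gamma\sigma_0}\Gamma^\sharp+C_0h^\gamma .$$
Hence $\Gamma^\sharp\le2|\Gamma|+C_0h^\gamma$ if $\sigma_0$ is large, and therefore
\begin{equation}\label{crude}
|\xi L-\Gamma|\le\frac12|\Gamma|+C_0h^\gamma,\qquad|\Gamma_\sigma|\le\frac3\sigma|\Gamma|+C_0h^\gamma .
\end{equation}

Let $h_*$ be small, with the same dependence as $C_0$. If (ii) fails, then
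\begin{equation}\label{crit}
\la(T-h_1)>h_1^{1+\gamma/4}\quad\mbox{for some }h_1\le h_* .
\end{equation}
Assume \eqref{crit}. From now on, constants may also depend on $h_1$. By \eqref{crude}, the inequality $|\Gamma|>h^{\gamma/2}$ holds at $h_1$. As long as it holds, $|\Gamma_\sigma/\Gamma|\le4/\sigma<\gamma/2$, so it holds for all $h\le h_1$. Consequently $\log|\Gamma|=O(\log\sigma)$ and $|\xi|L\sim|\Gamma|$. Since $L=\sigma-2\log|\xi|+O(1)$, we conclude that
\begin{equation}\label{L}
L=\sigma+O(\log\sigma).
\end{equation}

\step{2}{Sharp asymptotics}
Let $2h\le h_1$ and $b=\Gamma(h)/\sigma$. We apply \eqref{loc} to $w=\bp-bp_0$. By \eqref{short} and $\beta(\cV p_0)=2$,
$$\int_{T-4h}^t\cE(t,t')\cV p_0\,dt'=-\log\frac h{\la(t)^2}+O(1)$$
in the quadratic mean over $I_{2h}$. So, compared with \eqref{cf}, $f$ changes by $O(|b|)$ and $c$ becomes $\Gamma-b\log(h/\la(t)^2)+O(\sfe)$. By \eqref{L},
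$$\log\frac h{\la(t)^2}=\sigma+O\Big(\log\sigma+\Big|\log\frac{T-t}h\Big|\Big).$$
Hence $m\le C\eps\bar m+O(|\Gamma|\sigma^{-1}\log\sigma)$, where $C$ is universal. Take envelopes and use $|\Gamma_\sigma/\Gamma|\le4/\sigma$. This gives $\sfe=O(|\Gamma|\sigma^{-1}\log\sigma)$. Lemma \ref{mod} now yields
$$\xi=\frac\Gamma\sigma\Big(1+O\Big(\frac{\log\sigma}\sigma\Big)\Big),\qquad\frac{(\sigma\Gamma)_\sigma}{\sigma\Gamma}=O\Big(\frac{\log\sigma}{\sigma^2}\Big).$$
So $\sigma\Gamma$ has a limit $\kappa_0\ne0$, and
\begin{equation}\label{sharp}
i\zeta(T-h)=\kappa_0\frac h{\sigma^2}\Big(1+O\Big(\frac{\log\sigma}\sigma\Big)\Big),\qquad m(h)=O\Big(\frac{\log\sigma}{\sigma^2}\Big).
\end{equation}
By \eqref{close} and Lemma \ref{rough}, $|\zeta|=\la(1+O_0(h^{15/32}))$. This is the law in (i), with $\kappa=|\kappa_0|$.

\step{3}{The profile and the phase}
By Proposition \ref{glob} and \eqref{str}, $p(t)$ converges in $L^2$ as $t\to T$. By Lemma \ref{rough} so does $q(t)$, and hence so does $\qq(t)$.

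The stereographic coordinate $\mathsf w=(v_1+iv_2)/(1-v_3)$ satisfies $|\mathsf w|=|\omega|$ and $|\mathsf w_r+\mathsf w/r|\les(1+|\mathsf w|^2)|q|$. Let $\Theta=\arg\mathsf w(t,\la)$. Integrating as in Lemma \ref{scale} gives $|u-e^{\Theta R}Q(\cdot/\la)|\les r\hh$. By the definition of $q$, this implies
$$|\nabla(u-e^{\Theta R}Q(\cdot/\la))|\les\qq .$$
So it suffices to prove \eqref{res} on compact annuli. There $v$ is bounded in $H^1$ and $v_t$ in $H^{-1}$, so $v$ converges uniformly. The frames are bounded in $H^1$, hence uniformly precompact. Since $q$ converges, $v_r$ is precompact in $L^2$, and therefore converges. This proves \eqref{res}.

The angle between $e$ and the stereographic frame is the integral of the connection form. This gives
$$\Theta=-\arg\zeta+\int_\la^\infty\Im(\bar\omega q)\,dr,\qquad\Im(\bar\omega q)=-\frac{v_r\cdot Rv}{1-v_3}.$$
The integrand converges in $L^1$ on annuli. It is also $O((\la r^{-2}+\hh)|q|r)$, so small and large $r$ contribute uniformly little. The integral thus converges. In case (i), $\arg\zeta$ converges by \eqref{sharp}, and so does $\Theta$.
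\end{proof}

\section{Instability: proof of Theorem \ref{th2}}

\begin{lemma}\label{lip}
Let $u_1,u_2$ be solutions as in Theorem \ref{th1} with the same blow up time $T$. Assume that for $h\le h_0$ and $j=1,2$,
$$\frac12\le\frac{\la_1}{\la_2}(T-h)\le2,\qquad C_1^{-1}\le\frac{\sigma^2}h\la_j(T-h)\le C_1,\qquad m_j(h)\le C_1\frac{\log\sigma}{\sigma^2}.$$
If $h_0$ is small in terms of $C_1$, then at $t_0=T-h_0$,
$$|Z_1-Z_2|(t_0,\la_1(t_0))\le\sqrt{h_0}\,\|q_1(t_0)-q_2(t_0)\|_2 .$$
\end{lemma}

\begin{proof}
Let $\la=\la_1$, $d=q_1-q_2$, $\dd=|d|+\hh[d]$ and $\qq=\qq_1+\qq_2$. Set
$$a(t)=\la^{-1}|Z_1-Z_2|(t,\la),\qquad\mathfrak m(t)=\|q_1(\la\cdot)\|_X+\|q_2(\la\cdot)\|_X,\qquad w=(1+\cT)[d(\la\cdot)].$$
On $(t_0,T)$ define
$$D=\|w\|_{L^2X}+\|d\|_{L^\infty L^2}+\|d\|_{L^4L^4},\qquad D'=\|a\mathfrak m\|_{L^2}.$$
Both are finite by Proposition \ref{glob}, since $a\les1$.

\step{1}{The radiation}
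For $r\ge\la$, \eqref{ric} gives $|\pa_r(Z_1-Z_2)|\les r|d|+(|\omega_1|+|\omega_2|)|q_2||Z_1-Z_2|$. Also $\int_\la^\infty|\omega_j||q_2|dr\les\delta$. By Gronwall's lemma,
\begin{equation}\label{dZ}
|(Z_1-Z_2)(r)-(Z_1-Z_2)(\la)|\les\delta\la a+\int_\la^r|d|\rho\,d\rho .
\end{equation}
In the same way $|1/Z_1-1/Z_2|\les a/\la+\hh[d]$ for $r\le\la$. Hence $\nu$ changes by $O(a\sfs(y)+r\hh[d])$, and $v_3$ changes by $O(\sfs(y)+r\qq)$ times this amount. By \eqref{qeq}, the two potentials satisfy
$$|W^{(1)}-W^{(2)}|\les\frac1{\la\jb y^2}\Big(\frac a{\la\jb y^2}+a\qq+\dd\Big)+\cA(\qq\dd).$$
Now $id_t+\Delta d=W^{(1)}d+(W^{(1)}-W^{(2)})q_2$. So $w$ solves an equation of the form \eqref{peq}, with
$$\|g_1\|_{X'}\les\delta\|w\|_X+(a+\|d\|_2)\mathfrak m,\qquad\|F\|_{4/3}\les\|\qq\|_4^2\|d\|_4 .$$
Propositions \ref{lin} and \ref{glob}, together with \eqref{str}, give $D\les\|d(t_0)\|_2+D'$.

\step{2}{The parameter}
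For $h\le h_0$, subtract the identities \eqref{flux} for $u_1$ and $u_2$, with the same $\Psi$. By \eqref{dZ},
$$\int(Z_1-Z_2)\Psi\frac{dr}r=(Z_1-Z_2)(t,\la)\,(1+O(\delta))\log\frac\ell\la+O(\ell D).$$
Also $|\omega_1-\omega_2|\les r\Omega'$, where $\Omega'=a\la r^{-2}+\dd$. With $\Omega=\la r^{-2}+\qq$ and $|q|=|q_1|+|q_2|$, the formula for $\mathcal R$ gives
$$r^{-2}|\mathcal R_1-\mathcal R_2|\les\Omega'\cA(\Omega|q|)+\Omega\cA(\Omega'|q|)+\Omega\cA(\Omega|d|).$$
By \eqref{tri} and \eqref{lat}, the difference of the right sides of \eqref{flux} is
$$\les\|w\|_X+(a+D)\mathfrak m+D/\ell+\la a/h+\ell^{1/2}\|\qq\|_4^2\|d\|_4 .$$
Integrating over $I_h$, we get $\sigma(\la a)(T-h)\les\sqrt h(D+D')+\sup_{I_h}\la a$. Taking the supremum over smaller $h$ and absorbing the last term,
$$\sup_{I_h}\la a\les\frac{\sqrt h}\sigma(D+D').$$
We now sum over $h=2^{-j}h_0$ and use the hypotheses:
$$D'^2\le C(C_1)(D+D')^2\sum_j\Big(\frac{\log\sigma}\sigma\Big)^2 .$$
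The sum tends to $0$ with $h_0$. With step 1, this gives $D+D'\les\|d(t_0)\|_2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]\leavevmode

\step{1}{Nearby blow up solutions}
The constants $C_0$ and $h_*$ are uniform for data close to $u_0$ in $H^\infty$ and blow up times close to $T$. Fix $h_1$ such that $u$ satisfies \eqref{crit}. By continuity of the flow, all these nearby blow up solutions satisfy \eqref{crit}. Hence they satisfy \eqref{sharp} with uniform constants.

Fix $h_0$ small and compare the scales at $h=h_0$. We find a smaller neighborhood of $u_0$ and $\eps_0\in(0,h_0/4)$ with the following property. Every solution with data in this neighborhood and blow up time within $\eps_0$ of $T$ has a constant $\kappa$ within ten percent of that of $u$. So any two such solutions, translated in time so as to blow up simultaneously, satisfy the hypotheses of Lemma \ref{lip} for $h\le2h_0$.

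\step{2}{Moving the bubble}
Let $t_0=T-h_0$ and $r_0=\la(t_0)$. For small $\eta\in\mathbb C$, let $\hat Z^\eta$ solve the radial equations in \eqref{ric}, with $q=q(t_0)$ and $\hat Z^\eta(r_0)=Z(t_0,r_0)+\eta$. As in \eqref{dZ}, $\hat Z^\eta$ is Lipschitz in $\eta$ uniformly on $r\ge r_0$, and so is $1/\hat Z^\eta$ on $r\le r_0$. For large $\varrho$ define
\begin{align*}
Z^\eta&=Z+\chi(r/\varrho)(\hat Z^\eta-Z)&&(r\ge r_0),\\
1/Z^\eta&=1/Z+(1-\chi(\varrho r))(1/\hat Z^\eta-1/Z)&&(r\le r_0).
\end{align*}
Let $q^\eta=q$ outside the two transition zones. Inside them $|\omega^\eta|^{\pm1}\le\frac12$, so the radial equations in \eqref{ric} can be solved for $q^\eta$. These equations give
\begin{equation}\label{fam}
\|q^\eta-q^{\eta'}\|_2\le C\varrho^{-1}|\eta-\eta'|,
\end{equation}
with $C$ independent of $\varrho$.

The functions $\nu^\eta$ and $v_3^\eta$ associated with $Z^\eta$ solve the radial equations in \eqref{ode}. Starting from the frame of $u(t_0)$ at $r=2\varrho$, integrate inwards the linear equations of a parallel frame in which $v_r$ has coordinate $q^\eta-\nu^\eta/r$. The vertical components of this frame solve the same linear system as $(\nu^\eta,v_3^\eta)$, so they coincide with them.

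We obtain a smooth map $u^\eta(t_0)\in\Sigma$ with fields $q^\eta$ and $Z^\eta$, which depends continuously on $\eta$. It equals $u(t_0)$ for large $r$, and a rotation of $u(t_0)$ about $e_3$ for small $r$. For small $\eta$ we can solve \eqref{sm} backwards to $t=0$, and this defines $u^\eta_0$.

\step{3}{Conclusion}
Let $T_\eta$ be the lifespan of $u^\eta$. For small $\eta$, the data lie in the neighborhood of step 1 and $T_\eta>T-\eps_0$. Suppose that $T_\eta,T_{\eta'}\le T+\eps_0$. Apply Lemma \ref{lip} at time $t_0$ to $u^\eta$ and $u^{\eta'}(\cdot+T_{\eta'}-T_\eta)$.

For $|t-t_0|\le2\eps_0$ the solutions are uniformly smooth. So $q$ is Lipschitz in time with values in $L^2$, and $Z$ is Lipschitz in time near $r=r_0$. By Gronwall's lemma, $|Z^\eta-Z^{\eta'}|\ge\frac12|\eta-\eta'|$ near $r_0$ at time $t_0$. With \eqref{fam}, we obtain
$$\frac12|\eta-\eta'|\le C\varrho^{-1}|\eta-\eta'|+C'|T_\eta-T_{\eta'}| .$$
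Fix $\varrho>4C$. Then $|\eta-\eta'|\le4C'|T_\eta-T_{\eta'}|$. So the set $\{\eta:T_\eta\le T+\eps_0\}$ is the image of a subset of $\R$ under a Lipschitz map. It lies on a Lipschitz curve, and in particular its complement is dense in the disc.
\end{proof}

\end{document}
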